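\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist{noitemsep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\eps}{\epsilon}
\newcommand{\size}{\operatorname{size}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Fully-dynamic Approximate Minimum $k$-Cut\\ in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully-dynamic algorithm that maintains a $(1+\eps)$-approximate minimum $k$-cut of a weighted graph in $2^{O(k^2)}(\log n/\eps)^{O(k)}$ randomized amortized update time, which is polylogarithmic for fixed $k$ and $\eps$. Approximation schemes with sublinear update time were known only for $k=2$. The algorithm also handles hypergraphs of bounded rank and balanced directed graphs. It is exact for $k$-cuts of size at most $s$, in $2^{O(k^2)}(s\log n)^{O(k)}$ update time. Under the OMv conjecture, a polynomial dependence on $1/\eps$ and on $s$ is necessary already for $k=3$.

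The main technical ingredient is a dynamic program that optimizes any local cost function against all near-minimum $k$-cuts. It runs on a hierarchy of an auxiliary graph in which the optimum cuts only $O(k)$ edges.
\end{abstract}

\section{Introduction}

A $k$-cut of a graph is a partition of its vertices into $k$ nonempty parts, and the minimum $k$-cut problem asks to minimize the weight of the edges between the parts. The case $k=2$ is the minimum cut problem, which can be solved in near-linear time~\cite{Kar00,HLRW}. For fixed $k$ the problem is polynomial~\cite{GH,KS,Tho08}, and the best bound for $k\ge3$ is $\tilde O(n^{k-1})$~\cite{Vau}. The exponent presumably has to grow with $k$~\cite{Dow}, but approximation avoids this. Lokshtanov, Saurabh, and Surianarayanan~\cite{LSS} gave a $(1+\eps)$-approximation in $(k/\eps)^{O(k)}n^{O(1)}$ time, and Li and Vaughn~\cite{LV} recently obtained near-linear time for fixed $k$ and $\eps$ on unweighted multigraphs.

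Under edge insertions and deletions, comparable guarantees are known only for $k=2$. Thorup~\cite{Tho07} maintains a $(1+o(1))$-approximate minimum cut in $\tilde O(\sqrt n)$ update time, and El-Hayek, Henzinger, and Li~\cite{EHL25} reduced this to $n^{o(1)}$ amortized time. In a second paper~\cite{EHL26} they extended the result to weighted graphs, and gave a deterministic exact algorithm for cut-sizes up to $2^{\Theta(\log^{3/4-\delta}n)}$, improving on Jin, Sun, and Thorup~\cite{JST}. With randomization, El-Hayek, Henzinger, Lolck, and Zheng~\cite{EHLZ} reach all cut-sizes $n^{o(1)}$. For unrestricted cut-sizes, the exact problem has $\tilde O(n^{12/13})$ update time~\cite{KK}. For $k\ge 3$ we know of no $(1+\eps)$-approximation with sublinear update time.

In this paper, we give such an approximation for every fixed $k$, with \emph{polylogarithmic} update time. The special case $k=2$ is the bound asked for in~\cite{GHN}. The algorithm never uses that the cut it looks for is a minimum cut, only that it is within a constant factor of one. As a result, it can optimize many objectives other than the cut-size.

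\textbf{Our main result and its applications.} We state the result for hypergraphs whose hyperedges carry their own cost functions.

\begin{definition}[Local Costs]
An \emph{instance} consists of a set $V$ of $n$ vertices and a collection of hyperedges, each with between $2$ and $r$ vertices. A hyperedge $e$ has an integer weight $w_e\ge1$ and a function $f_e:[k]^e\to[0,1]$ that vanishes on constant colorings. A \emph{$k$-cut} is a surjective coloring $\chi:V\to[k]$, and
\[
\size(\chi)=\sum_{e:\ \chi\text{ is not constant on }e}w_e,\qquad \cost(\chi)=\sum_e w_ef_e(\chi|_e).
\]
We write $\lambda$ for the minimum size and $\OPT$ for the minimum cost of a $k$-cut.
\end{definition}

\begin{problem}[Bounded Dynamic $k$-Cut]\label{pb:main}
We are given integers $s,\alpha\ge1$ and an instance undergoing insertions and deletions of hyperedges. After each update, either correctly report ``$\lambda>s$'', or output the cost of an implicitly stored $k$-cut $\chi$ such that $\cost(\chi)\le\cost(\chi')$ for every $k$-cut $\chi'$ with $\size(\chi')\le\min\{s,\alpha\lambda\}$.
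\end{problem}

\begin{theorem}\label{thm:main}
Let $a=\alpha rk$. There is a randomized algorithm for Problem~\ref{pb:main} with $(2^a s\log n)^{O(a)}$ amortized update time. It succeeds with high probability against an oblivious adversary, and returns the color of any queried vertex in $\tilde O(a)$ time.
\end{theorem}

The first application is the case $r=2$ and $\alpha=1$, with $f_e=1$ on all non-constant colorings.

\begin{theorem}[Fully Dynamic Exact $k$-Cut]\label{thm:exact}
A minimum $k$-cut of a fully-dynamic graph can be maintained exactly, whenever its size is at most $s$, in $2^{O(k^2)}(s\log n)^{O(k)}$ amortized update time.
\end{theorem}

The second application removes the bound on the size. For an integer $\beta\ge1$, call an instance \emph{$\beta$-balanced} if $\size(\chi)\le\beta\cost(\chi)$ for all $k$-cuts $\chi$.

\begin{theorem}[Fully Dynamic Approximate $k$-Cut]\label{thm:approx}
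Let $0<\eps\le1$ and $a=\beta rk$. In a fully-dynamic instance that is always $\beta$-balanced, one can maintain a $k$-cut $\chi$ and a value in $[\cost(\chi),(1+\eps)\OPT]$ in $(2^a\log n/\eps)^{O(a)}$ amortized update time. In particular, a $(1+\eps)$-approximation can be maintained for:
\begin{enumerate}
\item minimum $k$-cut in weighted graphs, in $2^{O(k^2)}(\log n/\eps)^{O(k)}$ update time;
\item minimum $k$-cut in weighted hypergraphs of rank $r$, in $(2^{rk}\log n/\eps)^{O(rk)}$ update time;
\item minimum directed cut in weighted digraphs in which the two directions of every cut differ by a factor of at most $\gamma\ge1$, in $(2^\gamma\log n/\eps)^{O(\gamma)}$ update time.
\end{enumerate}
\end{theorem}

The first two items have $\beta=1$. For the third, take $k=2$ and $\beta=\lceil1+\gamma\rceil$, and let an arc cost $1$ when its tail has color $1$ and its head has color $2$. Both theorems hold with high probability against an oblivious adversary.

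\paragraph{A note on the dependence on $\eps$ and $k$.} For constant $\eps$, the update time in item~1 is $n^{o(1)}$ as long as $k=o(\sqrt{\log n})$. Taking $\eps<1/n^2$ solves the static problem exactly on simple graphs, so the reduction from Clique in~\cite{Dow} rules out update time $f(k)(\log n/\eps)^{o(k)}$ under the Exponential Time Hypothesis. We also show that exact minimum $3$-cut requires $n^{1-o(1)}$ update time under the OMv conjecture. We do not obtain deterministic or worst-case bounds, and we do not optimize the constants in the exponents.

\textbf{Organization.} Section~\ref{sec:prelim} fixes notation and tools, and Section~\ref{sec:overview} is an overview. Section~\ref{sec:bonds} shows how to find small cuts with two large sides, and Section~\ref{sec:hier} uses this to maintain a cluster hierarchy. Section~\ref{sec:patch} maintains a dynamic program on the hierarchy. Sections~\ref{sec:dyn} and~\ref{sec:weights} prove Theorems~\ref{thm:main} and~\ref{thm:approx}. Section~\ref{sec:lower} contains the lower bound.

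\section{Preliminaries}\label{sec:prelim}

\paragraph{Problem Definition.} The vertex set is fixed, $n\ge k\ge2$, and the instance is initially empty. The number of updates, the weights, and all parameters are bounded by $n^{O(1)}$. Each $f_e$ can be evaluated in $r^{O(1)}$ time, and arithmetic on costs takes $\tilde O(1)$ time, where $\tilde O$ hides a fixed power of $\log n$. Update time $T$ means that $U$ updates, including initialization, take $O((n+U)T)$ time.

\paragraph{Definitions and Notations.} Graphs may have parallel edges. Edges have identifiers in $[N]$, where $n\le N=n^{O(1)}$. An edge or hyperedge \emph{crosses} a set $X$ if it has vertices both in $X$ and outside $X$. We write $\partial X$ for the number of edges crossing $X$ in the graph $H$ under consideration, and call $X$ connected if $H[X]$ is. An edge is \emph{bichromatic} if its endpoints have different colors.

\begin{theorem}[\cite{HDT}]\label{thm:hdt}
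A minimum spanning forest of an initially empty graph can be maintained deterministically under edge insertions and deletions in $O(\log^4n)$ amortized update time.
\end{theorem}

Each update changes at most two edges of this forest. We store forests in Euler tour trees~\cite{HK}, which support the following \emph{component queries} in $\tilde O(1)$ time each: test connectivity, take the sum or minimum of vertex values over a component, and add a number to all vertex counters of a component. We can also attach keyed items to vertices and list the $t$ smallest items of a component in $\tilde O(t+1)$ time, where the counter of the vertex may serve as the primary key. An edge update or a change at one vertex affects $O(1)$ components. So we can also keep a list of the components whose sums and minima satisfy a given condition.

The next lemma is a standard, easily evaluated variant of the families in~\cite{CCHPP}.

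\begin{lemma}\label{lem:colorings}
For integers $c,t\ge1$ there is a family of $(2ct\log N)^{O(c)}$ blue-red colorings of $[N]$, each evaluable in $O(c)$ time, with the following property. For all disjoint $A,A'\subseteq[N]$ with $|A|\le c$ and $|A'|\le t$, some coloring makes $A$ blue and $A'$ red.
\end{lemma}
\begin{proof}
Take one coloring for each of the first $\lfloor ct\log_2N\rfloor+1$ primes $p$ and each set of at most $c$ residues modulo $p$, in which these residues are blue. The product of all differences between $A$ and $A'$ is at most $N^{ct}$, so one of the primes divides none of them.
\end{proof}

In a \emph{greedy forest packing} $T_1,\dots,T_M$, every edge starts with an integer \emph{initial load}, by default $0$. In round $i$, we let $T_i$ be the minimum spanning forest under the current loads, with ties broken by identifiers, and increase the load of its edges by one. The following is due to Thorup and Karger~\cite{TK}; we repeat the argument because we need initial loads.

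\begin{lemma}\label{lem:dynpack}
A greedy forest packing can be maintained deterministically in $\tilde O(M^2)$ amortized update time. An update changes $O(M)$ final loads and $O(M)$ edges of each forest.
\end{lemma}
\begin{proof}
Consider the deletion of an edge $e$; an insertion is the reverse. We claim that after $i$ rounds no edge $f\ne e$ has a smaller load in the new packing than in the old one. In the induction step we only need to consider an edge $f$ of the old $T_{i+1}$ whose two loads are equal. Every edge that precedes $f$ in the new order also precedes it in the old order. So $f$ is in the new $T_{i+1}$, which proves the claim. In each round, the total load added to edges other than $e$ is at most one larger in the new packing. Hence at most $i$ of their loads differ after $i$ rounds. We keep one instance of Theorem~\ref{thm:hdt} per round and update them in order. The $i$-th instance receives $O(i)$ updates.
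\end{proof}

\paragraph{Choice of parameter values.} Sections~\ref{sec:bonds} to~\ref{sec:patch} have one integer parameter $c\ge1$. We set
\[
L=\lceil\log_2n\rceil,\quad q=\lfloor\log_2N\rfloor+1,\quad d=4cq,\quad \sigma=4^{c+1},\quad K=60\sigma d,\quad \Lambda=(c+1)K .
\]
Thus $K=2^{O(c)}\log n$, and a factor $K^{O(c)}$ absorbs all polylogarithmic factors.

\section{Technical Overview}\label{sec:overview}

\subsection{Overview of \cite{EHL26} and \cite{LSS}}
The algorithm of~\cite{EHL26} refines a dynamic expander decomposition~\cite{GRST} along boundary-sparse cuts~\cite{HLRW}, contracts the clusters, and recurses. A minimum cut is either found by a local search, or it is uncrossed with the clusters and survives the contraction. Two features stand in our way. The recourse multiplies from level to level, which leads to the $n^{o(1)}$ bound. Moreover, uncrossing preserves only the size of a cut. It can destroy parts of a $k$-cut, and the parts of an optimal $k$-cut may appear on different levels.

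The static algorithm of~\cite{LSS} samples the graph so that the optimum has size $s=\mathrm{polylog}(n)$. It then finds a tree that the optimum crosses $O(k)$ times~\cite{Tho08}, and runs a dynamic program over a decomposition into parts that no cut of size $s$ divides evenly. We follow this outline, but need a decomposition and a dynamic program that can be updated quickly.

\subsection{Our techniques}
\paragraph{Decomposing a sparser graph.} We can maintain a suitable decomposition only at a cost exponential in the cut-size, which is too much for $s=\mathrm{polylog}(n)$. We therefore decompose the graph $H=T\cup R$, where $T$ is a tree from a greedy packing and $R$ contains each edge of the input with probability about $1/s$. With constant probability the optimum avoids $R$, and then it cuts only $c=O(k)$ edges of $H$. At the same time, every set with a small boundary in $H$ has a polylogarithmic boundary in the input. So $H$ determines the decomposition, and the input only supplies the costs.

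\paragraph{A hierarchy with additive recourse.} As in~\cite{HDT}, we give each edge of $H$ a level, and clusters of level $\ell$ have at most $2^\ell$ vertices. We repair two kinds of defects. One is a boundary-sparse cut with no slack. Clusters without such cuts are well-linked in the sense of~\cite{Cha}, and can be contracted without loss, as in the work of Korhonen~\cite{Kor}. The other is a small cut with two large sides, which we detect by a dynamic version of randomized contractions~\cite{KT,CCHPP}. Each repair changes the clusters of a single level and lowers a potential of that level. The recourse therefore adds up over the levels.

\paragraph{A dynamic program on patches.} Inside any cluster, a coloring with at most $c$ bichromatic edges is constant outside a few smaller clusters with small boundary. These clusters form at most $c$ connected groups, which we call patches. Each vertex lies in few patches, so we can store all of them. The optimal colorings of a cluster are then assembled from the patches at its boundary and the cheapest patches in its interior.

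\section{Finding Wide Bonds}\label{sec:bonds}

Let $J$ be a dynamic graph whose edges are either \emph{rigid} or \emph{soft}. Each vertex $v$ has an integer weight $\mu(v)$ that is at least the number of soft edges at $v$. A \emph{bond} is a partition $(X,Y)$ of a component of $J$ into two nonempty connected sets with only soft edges between them. Its \emph{order} is the number of these edges. It is \emph{wide} if $\mu(X)>K$ and $\mu(Y)>K$.

\begin{theorem}\label{thm:bonds}
There is a deterministic data structure that, on request, either returns the edges of a wide bond of order at most $d$, or correctly reports that no wide bond has order at most $c$. Edge updates, weight changes, and requests take $K^{O(c)}$ amortized time.
\end{theorem}

\begin{algo}[Wide Bonds]
For each coloring of Lemma~\ref{lem:colorings} with $t=2cK$, maintain:
\begin{enumerate}
\item The \emph{blocks}, which are the components formed by the rigid edges and the red soft edges. A soft edge is \emph{live} if it is blue and each of its endpoints lies in a block of weight more than $K$.
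\item A greedy packing of $M=cq$ forests of $J$, in which live edges have initial load $0$ and all other edges have initial load $-M-1$. For $\theta\ge0$, let $A_\theta$ be the set of edges of final load at least $\theta$. All these edges are live.
\item For $0\le\theta<q$, the list of \emph{promising} components of $J-A_\theta$. These are the components that are not entire components of $J$ and contain at most $d$ endpoints of edges of $A_\theta$, counted with multiplicity.
\end{enumerate}
On a request, if no promising component exists, report that there is no wide bond of order at most $c$. Otherwise, temporarily delete the edges crossing a promising component, and let $uv$ be one of them. Reinsert them one by one, skipping each edge that would connect $u$ to $v$. Return the skipped edges.
\end{algo}

\subsection{Correctness}
The skipped edges form a bond of order at most $d$. They are live, so the blocks of $u$ and $v$ lie entirely on opposite sides. Hence the bond is wide.

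\begin{lemma}
If there is a wide bond of order at most $c$, then there is a promising component.
\end{lemma}
\begin{proof}
For each endpoint $v$ of an edge of the bond, start with the component of $v$ formed by rigid edges. Grow it within its side, adding one soft edge and one more such component at a time, until its weight exceeds $K$. Each of these components has weight at least $1$, so at most $K$ soft edges are used. Some coloring makes all these edges red, at most $2cK$ in total, and makes the edges of the bond blue. For this coloring the edges of the bond are live.

Every forest contains an edge of the bond, so $A_q\neq\emptyset$. Since $|A_0|\le N<2^q$, there is a $\theta<q$ with $|A_{\theta+1}|\ge|A_\theta|/2>0$. Let $\kappa$ be the number of components of $J-A_\theta$ minus the number of components of $J$. In every round, all edges outside $A_\theta$ have load less than $\theta$, so the forest uses at most $\kappa$ edges of load at least $\theta$. Every edge of $A_{\theta+1}$ was used in some round in which its load was $\theta$. Hence $|A_{\theta+1}|\le M\kappa$, so $\kappa\ge1$, and the edges of $A_\theta$ have at most $4M\kappa=d\kappa$ endpoints. More than $\kappa$ components of $J-A_\theta$ are not components of $J$, and one of them contains at most $d$ endpoints.
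\end{proof}

\subsection{Running time analysis}
There are $K^{O(c)}$ colorings. An update affects $O(1)$ blocks. Another edge can change between live and not live only if it is incident to one of these blocks whose weight is at most $K$, before or after the update. There are $O(K)$ such soft edges, and component queries list them. Each change is one deletion and one insertion for Lemma~\ref{lem:dynpack}.

To recognize promising components, we keep a minimum spanning forest of $J$ in which the edges of $A_\theta$ have weight $1$ and all others have weight $0$. A component of $J-A_\theta$ is not a component of $J$ exactly when it is incident to a forest edge of weight $1$. Both conditions are thus conditions on sums over the component. A request takes $\tilde O(d)$ time once a promising component is chosen. This proves Theorem~\ref{thm:bonds}.

\section{The Cluster Hierarchy}\label{sec:hier}

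Let $H$ be a dynamic graph on $V$. We give each edge a \emph{level} in $\{1,\dots,L\}$. For $0\le\ell\le L$, let $H_\ell$ consist of the edges of level at most $\ell$. Its components are the \emph{clusters of level $\ell$}. Clusters of different levels are different objects, even if they have the same vertices. We maintain two invariants.
\begin{enumerate}[label=(I\arabic*)]
\item A cluster of level $\ell$ has at most $2^\ell$ vertices.
\item An edge of level more than $\ell$ joins two different clusters of level $\ell$.
\end{enumerate}
A cluster $D$ is \emph{below} a cluster $C$ if $D\subseteq C$ and $D$ has smaller level. It is a \emph{child} of $C$ if the levels differ by one. Let $X$ be a union of children of a cluster $C$ of level $\ell$. The \emph{stubs} of $X$ are the edges from $X$ to $V\setminus C$. Its \emph{volume} $\vol(X)$ is the sum of $\partial D$ over the children $D\subseteq X$. By (I2), this is the number of endpoints in $X$ of edges of level at least $\ell$.

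\begin{definition}
A \emph{division} of a cluster $C$ is a partition $(X,Y)$ of $C$ into two nonempty unions of children. We always write $j$ for its \emph{order}, the number of edges between $X$ and $Y$, and $x,y$ for the numbers of stubs of $X$ and $Y$. A \emph{separation} is a division with $X$ and $Y$ connected. It is \emph{thin} if $j\le c$ and $j<\min\{x,y\}$. It is \emph{wide} if $\vol(X),\vol(Y)>K$. The hierarchy is \emph{stable} if no cluster has a thin separation or a wide separation of order at most $c$.
\end{definition}

\begin{theorem}\label{thm:hier}
A stable hierarchy can be maintained deterministically in $K^{O(c)}$ amortized update time, with at most $dKL$ amortized level changes per update.
\end{theorem}

\begin{algo}[Maintaining the hierarchy]\label{alg:hier}
An inserted edge receives the smallest level at which its endpoints share a cluster, or level $L$ if there is none. A deleted edge is simply removed. Then, until the hierarchy is stable, find a separation $(X,Y)$ of a cluster $C$ of some level $\ell$ that is thin, or wide and of order at most $d$. Apply one of the following \emph{repairs}.
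\begin{enumerate}
\item \textsc{Merge}: If the separation is not thin and has a side $Z$ with $|Z|\le2^{\ell-1}$ and $\partial Z\le5d$, lower all edges of level $\ell$ inside $Z$ to level $\ell-1$.
\item \textsc{Split}: Otherwise, raise the edges between $X$ and $Y$ to level $\ell+1$.
\end{enumerate}
\end{algo}

\subsection{Correctness}
In a \textsc{Merge} we have $\vol(Z)>K>\partial Z$. So $Z$ contains at least two children, and $\ell\ge2$. The repair replaces these children by the single cluster $Z$ of level $\ell-1$. A \textsc{Split} replaces $C$ by the two clusters $X$ and $Y$ of level $\ell$. It never happens at level $L$, where there are no stubs and the smaller side can be merged. In both cases no other cluster changes, and (I1) and (I2) are preserved. Insertions and deletions also preserve them.

\begin{lemma}\label{lem:division}
In a stable hierarchy, every division of order $j\le c$ satisfies
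\[ \text{(a) } \min\{x,y\}\le j,\qquad\text{(b) }\min\{\vol(X),\vol(Y)\}\le cK. \]
\end{lemma}
\begin{proof}
(a) Suppose $j<\min\{x,y\}$. Some component of $H[X]$ has more stubs than edges to $Y$. Replacing $X$ by this component and $Y$ by its complement in $C$ preserves the inequality, so assume that $X$ is connected. Some component $Y'$ of $H[Y]$ has more stubs than edges to $X$. Then $(C\setminus Y',Y')$ is a thin separation, a contradiction.

(b) Together, $H[X]$ and $H[Y]$ have at most $c+1$ components. Suppose two of them, $Z$ and $Z'$, have volume more than $K$. Let $Y'$ be the component of $H[C\setminus Z]$ containing $Z'$. Then $(C\setminus Y',Y')$ is a wide separation of order at most $c$, a contradiction. So one side consists of at most $c$ components, each of volume at most $K$.
\end{proof}

A cluster $D$ is \emph{light} if $\partial D\le\Lambda$. The following is the property of stable hierarchies that we use later.

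\begin{proposition}[Covering]\label{prop:cover}
Let $C$ be a cluster of level $\ell\ge1$ in a stable hierarchy, and let $\chi$ be a coloring of $C$ with at most $c$ bichromatic edges in $H[C]$. Then for some color $b$, the vertices whose color is not $b$ are covered by at most $2c^3KL$ light clusters below $C$.
\end{proposition}
\begin{proof}
Let $S$ be a color class. We show that $S$ or $C\setminus S$ is covered by at most $c^2KL$ light clusters below $C$. If the second case occurs for some class, we take its color as $b$. Otherwise we take the union of the covers of the at most $c+1$ nonempty classes.

For $i=1,\dots,\ell-1$ we uncross $S$ with the clusters of level $i$ in $C$. Before step $i$, the set $S$ is a union of clusters of level $i-1$ and is crossed by at most $c$ edges of $H[C]$. So it induces a division, of order at most $c$, in at most $c$ clusters $D$ of level $i$. For each such $D$ in turn, Lemma~\ref{lem:division}(a) gives a side with at most $j$ stubs. We move this side into or out of $S$, so that $D$ is no longer divided. This does not increase the number of crossing edges.

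If $D$ is light, it covers the moved vertices. Otherwise, consider the side of volume at most $cK$ given by Lemma~\ref{lem:division}(b). The other side has more than $\Lambda-cK\ge j$ stubs, so it is the side of small volume that moves. It consists of at most $cK$ children, all light. Thus the vertices moved in step $i$ are covered by $c^2K$ light clusters.

In the end $S$ is a union of children of $C$. By Lemma~\ref{lem:division}(b), $S$ or $C\setminus S$ consists of at most $cK$ light children. These children and the clusters covering the moved vertices form the required cover.
\end{proof}

\subsection{Bounding the number of level changes}
For an integer $z\ge0$ define
\[
g_1(z)=\sum_{i=1}^z2^{\min\{i,\,2c+2\}},\qquad g_2(z)=\max\{0,z-3d\},\qquad g=g_1+3\sigma g_2 .
\]
These functions are convex and vanish at $0$, so they are superadditive. The increments of $g_1$ lie in $[2,\sigma]$, and those of $g$ lie in $[2,4\sigma]$. A cluster $C$ of level $\ell$ has potential $g(\partial C)$, plus a \emph{bonus} of $9\sigma d$ if $|C|>2^{\ell-1}$ and $\partial C>4d$. Let $\Phi\ge0$ be the sum of the potentials of all clusters. Initially $\Phi=0$.

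\begin{lemma}\label{lem:potential}
A \textsc{Split} lowers $\Phi$ by at least $1$, and a \textsc{Merge} of $Z$ lowers it by at least $\vol(Z)/2$. A deletion does not increase $\Phi$, and an insertion increases it by at most $KL$.
\end{lemma}
\begin{proof}
In a \textsc{Merge}, the children in $Z$ have total potential at least $\vol(Z)>K$. The new cluster has potential at most $g(5d)+9\sigma d\le29\sigma d<K/2$.

Consider a \textsc{Split}, with $x\le y$. We have $\partial C=x+y$, $\partial X=x+j$, and $\partial Y=y+j$. If $j<x$, then both $\partial X$ and $\partial Y$ are less than $\partial C$. In that case the total bonus does not grow, because at most one side has more than $2^{\ell-1}$ vertices.

\emph{Case 1: the separation is thin.} Let $p=\partial X$. Then $\partial C-\partial Y=p-2j\ge\max\{1,p-2c\}$. As $\partial Y\ge p$, this gives
\[ g_1(\partial C)-g_1(\partial Y)\ge\max\{1,p-2c\}\cdot2^{\min\{p+1,\,2c+2\}}. \]
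If $p\le2c+1$ then $g_1(p)=2^{p+1}-2$, and otherwise $g_1(p)=(p-2c)\sigma-2$. Either way the sum of the $g_1$-terms drops by at least $2$. The sum of the $g_2$-terms does not grow. This is clear if one of $g_2(\partial X),g_2(\partial Y)$ is zero, and otherwise their sum is $g_2(\partial C)+2j-3d$.

\emph{Case 2: $x\ge3d$.} Here $j\le d<x$. The sum of the $g_2$-terms drops by $3d-2j\ge d$. By superadditivity, the sum of the $g_1$-terms grows by at most $2\sigma d$. So $\Phi$ drops by at least $\sigma d$.

\emph{Case 3: the separation is not thin and $x<3d$.} Then $\partial X\le4d$. Since no \textsc{Merge} applies, $|X|>2^{\ell-1}$. Hence $|Y|<2^{\ell-1}$, and so $\partial Y>5d$ and $\partial C\ge y>4d$. Thus $C$ has the bonus, and neither $X$ nor $Y$ has it. The sum of the $g$-terms grows by at most $8\sigma d$, so $\Phi$ drops by at least $\sigma d$.

A deletion lowers boundaries and may break a cluster into two, whose boundaries add up to the old one. Neither increases $\Phi$. An insertion adds one to at most $2L$ boundaries, and may join two clusters of level $L$, which have potential $0$. So $\Phi$ grows by at most $2L(4\sigma+9\sigma d)\le KL$.
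\end{proof}

A \textsc{Split} changes at most $d$ levels and a \textsc{Merge} at most $\vol(Z)/2$. So Algorithm~\ref{alg:hier} terminates, with at most $dKL$ amortized level changes per update.

\subsection{Running time analysis}
It remains to find the separations. For each $\ell\ge1$ we run Theorem~\ref{thm:bonds} on $H_\ell$. The edges of level $\ell$ are soft, the others are rigid, and $\mu(v)$ is the number of edges of level at least $\ell$ at $v$. The wide bonds are exactly the wide separations of level $\ell$.

For thin separations, call a connected union $X$ of children of a cluster of level $\ell$ \emph{local} if $\vol(X)\le K$ and at most $c$ edges of level $\ell$ cross $X$. All local sets containing a vertex $v$ can be listed in $K^{O(c)}$ time. Indeed, start from the child containing $v$ and examine the edges of level $\ell$ that leave the explored set one at a time. Each edge is either followed or skipped. At most $K$ edges are examined, and we try all choices of at most $c$ positions to skip.

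We store every local set with $j<x$ at one of its vertices, with key $\partial X$ and identified by its level and crossing edges. Whether a set is stored depends only on its incident edges and their levels. So, around each update or repair, we list the local sets at the endpoints of the changed edges, remove the old ones, and add the new ones. We also keep the list of clusters $C$ of level $\ell$ that contain a stored set of level $\ell$ with $\partial X<\partial C$, which is equivalent to $j<y$.

Such a set yields a thin separation as in the proof of Lemma~\ref{lem:division}(a), using $O(c)$ component queries after temporarily deleting its $j$ edges. Conversely, suppose the list is empty and no wide separation has order at most $c$. A thin separation would then have a side of volume at most $K$, which would put its cluster on the list. So the hierarchy is stable.

Sizes, boundaries, and the edges to be lowered in a \textsc{Merge} are obtained by component queries. Each update and each level change therefore costs $K^{O(c)}$ time. This proves Theorem~\ref{thm:hier}.

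\section{The Patch Data Structure}\label{sec:patch}

\begin{theorem}\label{thm:patch}
Let an instance and a graph $H$ on the same vertex set be updated in batches. Suppose that after each batch
\begin{enumerate}[label=(P\arabic*)]
\item $H$ is connected, and
\item every set $X$ with $\partial X\le\Lambda$ is crossed by at most $B_0$ hyperedges.
\end{enumerate}
Let $B=r(B_0+\Lambda)+2c^3KL+k$. There is a deterministic data structure with $B^{O(c)}$ amortized time per update that, after each batch, finds a $k$-cut of minimum cost among those with at most $c$ bichromatic edges in $H$, if one exists. The color of a vertex can be queried in $\tilde O(c)$ time.
\end{theorem}

We maintain the hierarchy of Theorem~\ref{thm:hier} for $H$. By (P1), the only cluster of level $L$ is $V$, and it is light.

\subsection{Tables and patches}
A \emph{link} is a hyperedge or an edge of $H$. A \emph{portal} of a cluster $C$ is a vertex of $C$ on a link that crosses $C$. By (P2), the links crossing a light cluster have at most $B$ vertices in total.

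Let $\chi$ be a coloring of a light cluster $C$. Its \emph{order} is its number of bichromatic edges in $H[C]$, and its \emph{cost} is the total cost of the hyperedges contained in $C$. Its \emph{type} consists of its order, the set of colors it uses, and the colors of the portals. For every type of order at most $c$ that occurs, the \emph{table} of $C$ has an \emph{entry} with the minimum cost and a \emph{witness} coloring that attains it. A witness is stored as its bichromatic edges together with the colors of their endpoints, or as a single color if it is constant. This determines it, since $C$ is connected.

There are $B^{O(j+1)}$ types of order $j$. To see this, take a minimal subtree of $H[C]$ that contains the portals. The portals and branching vertices divide it into at most $2B$ paths, and at most $j$ of these contain a bichromatic edge. Choosing these paths, and a color for each of the at most $j+1$ remaining pieces, determines the colors of the portals. Also, at most $j+1$ colors are used.

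The answer to Theorem~\ref{thm:patch} is the cheapest entry of the table of $V$ that uses all $k$ colors. To answer queries, we delete its bichromatic edges from a copy of $H$ until the next batch, and test which of their endpoints the queried vertex is connected to. It remains to maintain the tables.

\begin{definition}[Patch]\label{def:patch}
A \emph{patch} $P$ consists of a \emph{base color} $b$, between $1$ and $B$ disjoint light clusters of level less than $L$, and for each of them an entry that uses some color other than $b$. Its \emph{height} $h$ is one more than the largest level of these clusters, and $V(P)$ is their union. We require:
\begin{enumerate}[label=(\roman*)]
\item for every partition of $V(P)$ into two nonempty sets, some link meets both;
\item no cluster of $P$ is below a light cluster of level less than $h$.
\end{enumerate}
The coloring $\chi_P$ of $V$ follows the witnesses on $V(P)$ and is $b$ elsewhere. The order and the cost of $P$ \emph{in} a cluster $C\supseteq V(P)$ are those of $\chi_P$ restricted to $C$.
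\end{definition}

Patches are \emph{independent} if they are disjoint and no link meets two of them. Independent patches inside $C$ with the same base color combine into one coloring of $C$, and their orders and costs in $C$ add up. The type, cost, and witness of this coloring are computable in $B^{O(1)}$ time for up to $c$ patches, from their entries and the links crossing their clusters and $C$.

\begin{lemma}\label{lem:enum}
Let $C$ be a cluster and $v\in C$. The patches $P$ of a given height $h$ with $v\in V(P)\subseteq C$ and order at most $j$ in $C$ can be listed in $B^{O(j+1)}$ time, given the tables of the levels below $h$.
\end{lemma}
\begin{proof}
By (ii), the only cluster through a vertex that $P$ can use is the highest light cluster of level less than $h$ containing that vertex. We encode $P$ by its base color $b$ and a process that reveals its clusters and entries, starting with the cluster of $v$.

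Call an edge $uu'$ of $H[C]$ \emph{open} if $u$ lies in a revealed cluster and has a color other than $b$, the vertex $u'$ does not lie in a revealed cluster, and the edge has not been closed. While there is an open edge, take the one with the smallest identifier. If it is bichromatic, close it. Otherwise $u'\in V(P)$, and we reveal its cluster. When no edge is open but $P$ is not exhausted, we start a new \emph{phase}: using (i), we reveal a cluster that shares a link with a revealed one. There are at most $B+j$ steps.

We claim that if there are several phases, then the union $U$ of the clusters revealed in any one phase is incident to a bichromatic edge of $H[C]$. This is clear if one of their entries is not constant. Otherwise no vertex of $U$ has color $b$. Since $U\ne C$, some edge $uu'$ of $H[C]$ has $u\in U$ and $u'\notin U$. Suppose it is monochromatic. It is not open at the end of the phase, so $u'$ was revealed in an earlier phase. But then the edge was open at the end of that earlier phase, a contradiction. So there are at most $\max\{1,2j\}$ phases.

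A step that follows an open edge and reveals a constant entry is determined by the previous steps. There are $O(j+1)$ other steps: the starts of phases, at most $j$ closings, and at most $j$ non-constant entries. Each is described by its position, its kind, and a cluster, with $B^{O(1)}$ choices, and by an entry. An entry of order $j'$ has $B^{O(j'+1)}$ choices, and these orders sum to at most $j$. So there are $B^{O(j+1)}$ codes. We decode each of them and test the result in $B^{O(1)}$ time.
\end{proof}

\subsection{Data structure and algorithm description}
We \emph{store} every patch whose order $j$ in $V$ satisfies $1\le j\le c$. Its \emph{anchor} is its smallest vertex. Its \emph{signature} consists of $b$, $h$, $j$, and the set of colors used by $\chi_P$. There are $B^{O(j)}$ signatures of order $j$. By Lemma~\ref{lem:enum}, each vertex lies in at most $Q_j=B^{O(j)}$ stored patches of order $j$.

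A stored patch of height $h$ is \emph{free} in a cluster $C$ of level $\ell\ge h$ if its anchor lies in $C$ and in no light cluster with level in $[h,\ell)$.

\begin{algo}[Computing a table]\label{alg:table}
Input: a light cluster $C$ of level $\ell$. If $\ell=0$, the table consists of the constant colorings. Otherwise:
\begin{enumerate}
\item Take as \emph{candidates} all patches of height at most $\ell$ inside $C$ that contain a portal of $C$ and have order in $C$ between $1$ and $c$.
\item For each signature of height at most $\ell$ and order $j$, list the $cB^2Q_j+1$ cheapest patches that are free in $C$, or all of them if there are fewer. Those that contain no portal of $C$ also become candidates.
\item For each color $b$, try every set of independent candidates with base color $b$ and total order at most $c$ in $C$. The empty set stands for the constant coloring $b$. Keep the cheapest coloring of each type.
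\end{enumerate}
\end{algo}

After a batch, let $W$ be the set of vertices on links that were inserted, deleted, or changed their level. A cluster of the old or the new hierarchy is \emph{touched} if it meets $W$. Let $W'$ consist of $W$ and the portals of all touched light clusters, old and new.

\begin{algo}[Handling a batch]\label{alg:batch}
Remove all stored patches that meet $W'$. Then, for $\ell=0,\dots,L$, store all patches of height $\ell$ and order in $[1,c]$ that meet $W'$, and run Algorithm~\ref{alg:table} on the touched light clusters of level $\ell$ of the new hierarchy.
\end{algo}

\subsection{Correctness}
\begin{lemma}
If the tables below level $\ell$ and the stored patches of height at most $\ell$ are correct, then Algorithm~\ref{alg:table} computes the table of $C$.
\end{lemma}
\begin{proof}
By (i), a patch with its anchor in $C$ and no portal of $C$ lies inside $C$. So all candidates lie inside $C$, and every computed entry belongs to an actual coloring. Conversely, let $\chi$ be a cheapest coloring of some type of order between $1$ and $c$. We transform it into a coloring that the algorithm tries.

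Take the color $b$ and the at most $B$ clusters of Proposition~\ref{prop:cover}. Replace each cluster by the highest light cluster of level less than $\ell$ that contains it, and discard those colored entirely $b$. The remaining clusters are disjoint and below $C$. On each of them, replace $\chi$ by the witness of the same type. A portal of $C$ inside such a cluster is also a portal of that cluster. So the type of $\chi$ is unchanged and its cost does not increase.

Group these clusters into connected components, where two clusters are adjacent if they share a link. The groups are independent patches of height at most $\ell$ that combine to $\chi$. Each has order at least $1$ in $C$, since otherwise it would give all of $C$ one color other than $b$. So there are at most $c$ of them. Those that contain a portal of $C$ are candidates.

Let $P$ be one of the patches that is not a candidate. It contains no portal of $C$, so its order $j$ and its cost are the same in $C$ and in $V$. Hence it is stored, and it is free in $C$ by the choice of its clusters. Step~2 therefore listed $cB^2Q_j+1$ patches with the signature of $P$ and no larger cost. Let $Z$ consist of the portals of $C$ and all vertices of links that cross a cluster of one of the other patches. Then $|Z|\le cB^2$, so some listed patch $P'$ avoids $Z$. It is a candidate.

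We claim that $P'$ is independent of the other patches. Let $D$ be one of their clusters. No link crossing $D$ meets $V(P')$, so by (i) it suffices to rule out $V(P')\subseteq D$. In that case the anchor of $P'$ lies in $D$. As $P'$ is free, the level of $D$ is less than the height of $P'$. Then the highest cluster of $P'$ contains $D$, and $V(P')=D$. But $D$ is disjoint from $V(P)$, so some edge of $H$ crosses $D$, and this edge meets $V(P')$. This contradiction proves the claim.

Replacing $P$ by $P'$ keeps the order and the colors of the portals, and does not increase the cost. It also keeps the set of colors. Indeed, for both $P$ and $P'$ this set is the union of the colors in the signature and the colors in the entries of the other patches. This is clear if the patch covers $V$. Otherwise some edge of $H$ leaves the patch, and its other endpoint lies in $C$ and in no other patch, so $b$ is used. Repeating the replacement for every non-candidate yields a set that is tried in Step~3.
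\end{proof}

\begin{lemma}
Algorithm~\ref{alg:batch} restores all tables and stored patches.
\end{lemma}
\begin{proof}
No link incident to an untouched cluster has changed. So it is a cluster of both hierarchies, with the same portals and the same table.

Let $P$ be a patch that avoids $W'$, in either of the two hierarchies. Its clusters are untouched. It is therefore a patch in the other hierarchy too, with the same cost and signature, unless (ii) fails there because of a touched light cluster $D$. Such a $D$ contains a cluster of $P$. It is disjoint from the highest cluster of $P$, since it would otherwise be contained in that untouched cluster. By (i), $P$ then contains a portal of $D$, which is impossible. So only patches meeting $W'$ change. The algorithm treats patches and tables in an order in which everything they depend on is already correct.
\end{proof}

\subsection{Running time analysis}
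We first explain how to list the links crossing a light cluster $C$ of level $\ell$. We maintain a minimum spanning forest of the graph that consists of $H_\ell$, with weight $0$, and a star of weight-$1$ edges on the vertices of every other link. A forest edge of weight $1$ incident to $C$ crosses $C$, and there is such an edge as long as some link crosses $C$. We repeatedly find one by a component query and delete the star of its link. At the end we reinsert the stars. This takes $B^{O(1)}$ amortized time.

Next we explain Step~2 of Algorithm~\ref{alg:table}. For each signature, say of height $h$, we keep a copy of the minimum spanning tree of $H$ with respect to the levels. The stored patches with this signature are items at their anchors. Every cluster spans a subtree, and a light cluster can be cut out and linked back with $O(\Lambda)$ operations. The counter of a vertex is the number of light clusters of level at least $h$ that contain it. In a batch, we subtract one on each old touched light cluster of level at least $h$, update the tree, and add one on each new one. Within $C$, a patch is free exactly when the counter of its anchor equals the number of light clusters of level at least $\ell$ containing $C$, which is the smallest possible value. So listing the items of $C$ by counter and then by cost produces the cheapest free patches first.

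There are $B^{O(j)}$ candidates of order $j\ge1$. Hence Step~3 tries $2^cB^{O(c)}$ sets, and a table takes $B^{O(c)}$ time. By Theorem~\ref{thm:hier}, an update contributes $B^{O(1)}$ amortized vertices to $W$ and $W'$, and $B^{O(1)}$ touched clusters. The old and new patches meeting $W'$ are listed by Lemma~\ref{lem:enum} with $C=V$. For the old ones we use a second copy of the hierarchy that lags one batch behind. In the first batch $W=V$ and there is nothing to remove. This proves Theorem~\ref{thm:patch}.

\section{The Dynamic Algorithm}\label{sec:dyn}

\subsection{Greedy packings and $k$-cuts}
We need a version of Thorup's theorem on tree packings and $k$-cuts~\cite{Tho08} (see also~\cite{CQX}) for approximate $k$-cuts, with a number of forests that is nearly linear in the cut-size.

\begin{lemma}\label{lem:respect}
Let $G$ be an unweighted graph with $m$ edges whose minimum $k$-cut has size $\lambda_G>0$. Let $F$ be the set of edges of a $k$-cut with $|F|\le\alpha\lambda_G$. In a greedy packing of $M\ge1+|F|\ln m$ forests, the average of $|T_i\cap F|$ is at most $20\alpha k$.
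\end{lemma}
\begin{proof}
Let $\rho=16k/\lambda_G$. If $\rho>1$ then $|F|<16\alpha k$, so assume $\rho\le1$.

For an edge set $A$, let $\kappa$ be the number of components of $G-A$. If $\kappa\ge k$, the $k-1$ components with the smallest boundaries and the union of the others form a $k$-cut, so $\lambda_G\le2k|A|/\kappa$. In any case $\kappa\le k+2k|A|/\lambda_G$. If $A$ consists of the edges whose load is above some threshold, then the next forest $T$ has at most $\kappa$ edges in $A$. Integrating over the level sets, every $\psi:E\to[0,1]$ that is a nondecreasing function of the current load satisfies
\begin{equation}\label{eq:level}
\sum_{f\in T}\psi(f)\le k+\frac{2k}{\lambda_G}\sum_{f\in E}\psi(f).
\end{equation}

Let $\zeta(z)=\ln(1+e^z)$. Its derivative is increasing, lies in $(0,1)$, and satisfies $\zeta'(z+1)\le e\,\zeta'(z)$. Let $z_i(f)$ be the load of $f$ after $i$ rounds minus $\rho i+\ln m$. Let $\Psi_i=\sum_f\zeta(z_i(f))$ and $S_i=\sum_f\zeta'(z_i(f))$. Then $\Psi_0\le1$. In round $i+1$, subtracting $\rho$ from all arguments lowers the sum by at least $\rho S_i/e$. Adding $1$ on $T_{i+1}$ then raises it by at most $e\sum_{f\in T_{i+1}}\zeta'(z_i(f))$. By \eqref{eq:level},
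\[ \Psi_{i+1}-\Psi_i\le-\frac{\rho S_i}{e}+ek+\frac{2ekS_i}{\lambda_G}\le3k. \]
Since $\zeta(z)\ge\max\{0,z\}$, the final loads on $F$ sum to at most $1+3kM+|F|(\rho M+\ln m)$. Dividing by $M$ gives at most $3k+1+16\alpha k\le20\alpha k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $c=21\alpha rk$ and $M=\lceil1+rs\ln N\rceil$.

\begin{algo}[Bounded Dynamic $k$-Cut]
Maintain the following.
\begin{enumerate}
\item The graph $G$ that contains, for each hyperedge $e$, $\min\{w_e,s+1\}$ copies of a star on the vertices of $e$.
\item A greedy packing $T_1,\dots,T_M$ of $G$ together with a fixed Hamiltonian path of \emph{dummy} edges, whose initial load is $M+1$.
\item Sets $R_1,\dots,R_t$ with $t=\Theta(\log n)$. Each edge inserted into $G$ joins each set independently with probability $1/(2rs)$.
\item For all $i$ and $j$, a copy of Theorem~\ref{thm:patch} for the original instance and the graph $H=T_i\cup R_j$, with $B_0=\lceil Crs\Lambda\ln n\rceil$ for a large constant $C$. The changes caused by one update form one batch.
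\end{enumerate}
Output the cheapest $k$-cut found by any copy, or ``$\lambda>s$'' if there is none.
\end{algo}

Every $T_i$ is a spanning tree, so (P1) holds. Dummy edges always have larger load than edges of $G$. So the edges of $G$ in the trees form a greedy packing of $G$, and each tree has one dummy edge fewer than $G$ has components. The trees depend only on the update sequence, so they are independent of the sets $R_j$.

\begin{lemma}
With high probability, (P2) holds for all copies at all times.
\end{lemma}
\begin{proof}
Fix a time and a copy. A set $X$ with $\partial X\le\Lambda$ is crossed by at most $\Lambda$ edges of $T_i$, and there are at most $2n^\Lambda$ sets with the latter property. If more than $B_0$ hyperedges cross such a set, then so do more than $B_0$ edges of $G$. The expected number of these edges in $R_j$ is at least $\frac C2\Lambda\ln n$. By a Chernoff bound, the probability that at most $\Lambda$ of them are in $R_j$ is at most $n^{-C\Lambda/16}$. A union bound over the sets, copies, and times finishes the proof.
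\end{proof}

\begin{lemma}
With high probability, whenever $\lambda\le s$ the output costs at most as much as every $k$-cut of size at most $\min\{s,\alpha\lambda\}$.
\end{lemma}
\begin{proof}
If $\lambda=0$, then $G$ has at least $k$ components. Removing $k-1$ dummy edges from $T_1$ gives a $k$-cut of cost $0$ with $k-1$ bichromatic edges in $T_1\cup R_1$.

Otherwise, fix a cheapest $k$-cut $\chi'$ of size at most $\min\{s,\alpha\lambda\}$, and let $F$ be its set of bichromatic edges in $G$. Every $k$-cut $\chi$ has between $\min\{\size(\chi),s+1\}$ and $r\size(\chi)$ bichromatic edges in $G$. Hence $\lambda_G\ge\lambda$ and $|F|\le\min\{rs,\alpha r\lambda_G\}$. By Lemma~\ref{lem:respect}, some $T_i$ contains at most $20\alpha rk$ edges of $F$. It has fewer than $k$ dummy edges. Each $R_j$ avoids $F$ with probability at least $1/2$, so with high probability one of them does. Then $\chi'$ has at most $c$ bichromatic edges in $T_i\cup R_j$, and this copy finds a $k$-cut that is at most as expensive.
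\end{proof}

An update changes at most $r(s+1)$ edges of $G$, and each of these changes $O(M)$ edges of each tree. There are $Mt$ copies, and $B=(2^cs\log n)^{O(1)}$. So the update time is $(2^cs\log n)^{O(c)}$, which proves Theorem~\ref{thm:main}.

\section{Dealing with Large Weights}\label{sec:weights}

We prove Theorem~\ref{thm:approx} by Karger's sampling method~\cite{Kar99}. It needs a bound on the number of near-minimum $k$-cuts in the style of~\cite{KS}.

\begin{corollary}\label{cor:count}
If $\lambda>0$, then for every integer $i\ge1$ there are at most $2n^{81irk}$ $k$-cuts of size at most $i\lambda$.
\end{corollary}
\begin{proof}
Replace each hyperedge $e$ by $w_e$ stars and take a sufficiently large greedy packing. By Lemma~\ref{lem:respect} and Markov's inequality, each of these $k$-cuts has at most $40irk$ bichromatic edges in at least half of the forests. A forest has fewer than $k$ components, so it admits at most $n^{40irk}k^{40irk+k}\le n^{81irk}$ such colorings.
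\end{proof}

\begin{algo}[Approximate Dynamic $k$-Cut]
Let $\eta=\eps/3$ and let $C$ be a large constant. For each of the $O(\log n)$ guesses $\hat\lambda=1,2,4,\dots$ up to the largest possible total weight, set
\[ p=\frac{C\beta^2rk\ln n}{\eta^2\hat\lambda}. \]
When a hyperedge is inserted, round $pw_e$ independently to one of the two nearest integers, with expectation $pw_e$, and drop the hyperedge if the result is $0$. Write $\size'$ and $\cost'$ for the resulting instance. Run Theorem~\ref{thm:main} on it with $\alpha=2\beta$ and $s=\lceil8\beta p\hat\lambda\rceil$.

Select the smallest guess whose data structure holds a $k$-cut $\chi$ with $\cost'(\chi)\le4p\hat\lambda$. Output $\chi$ and the value $\cost'(\chi)/((1-\eta)p)$.
\end{algo}

\begin{lemma}\label{lem:sample}
With high probability, whenever $\hat\lambda\le\lambda$, every $k$-cut $\chi$ satisfies $\size'(\chi)=(1\pm\eta)p\size(\chi)$ and $\cost'(\chi)=(1\pm\eta)p\cost(\chi)$.
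\end{lemma}
\begin{proof}
Both quantities are sums of independent variables in $[0,1]$, with expectation at most $p\size(\chi)$. Suppose $i\lambda\le\size(\chi)<(i+1)\lambda$. By a Chernoff bound, the probability that one of them deviates from its expectation by more than $(\eta/\beta)p\size(\chi)$ is at most $4n^{-Crki/3}$. By balance, a deviation of this size is at most $\eta p\cost(\chi)\le\eta p\size(\chi)$. Now take a union bound over all $i$, using Corollary~\ref{cor:count}, and over all guesses and times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
If $\lambda=0$, the guess $\hat\lambda=1$ is selected with $\cost'(\chi)=0$. This guess has $p\ge1$ and drops no hyperedge, so $\cost(\chi)=0$.

Now let $\lambda>0$, and let $\chi^*$ have cost $\OPT$. Note that $\OPT\le\lambda$ and $\size(\chi^*)\le\beta\OPT$. Call a guess \emph{good} if $\hat\lambda\le\lambda$ and $\OPT\le6\hat\lambda$. For a good guess, Lemma~\ref{lem:sample} gives
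\[ \size'(\chi^*)\le\tfrac43p\beta\OPT\le s\qquad\text{and}\qquad\size'(\chi^*)\le\tfrac43p\beta\lambda\le2\beta\min_\chi\size'(\chi). \]
So its data structure holds a $k$-cut $\chi$ with
\begin{equation}\label{eq:good}
(1-\eta)p\cost(\chi)\le\cost'(\chi)\le\cost'(\chi^*)\le(1+\eta)p\,\OPT .
\end{equation}
The guess with $\hat\lambda\le\lambda<2\hat\lambda$ is good, and by \eqref{eq:good} it passes the test $\cost'(\chi)\le4p\hat\lambda$. Hence the selected guess is at most $\lambda$. Its $k$-cut satisfies $\OPT\le\cost(\chi)\le4\hat\lambda/(1-\eta)\le6\hat\lambda$, so the selected guess is good as well. As $(1+\eta)/(1-\eta)\le1+\eps$, the output guarantee follows from \eqref{eq:good}. Finally, $s=O(\beta^3rk\log n/\eps^2)$, which gives the update time.
\end{proof}

\section{A Lower Bound for Exact $3$-Cut}\label{sec:lower}

In the OuMv problem, we preprocess a Boolean $t\times t$ matrix $A$ and then compute the Boolean product $u^\top Av$ for $t$ pairs of vectors that arrive online. The OMv conjecture implies that no algorithm with error probability $1/3$ does this in $O(t^{3-\delta})$ total time for a constant $\delta>0$~\cite{HKNS}.

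\begin{proposition}
Assume the OMv conjecture, and let $\delta>0$. The size of a minimum $3$-cut of a fully-dynamic simple graph cannot be maintained in $O(n^{1-\delta})$ amortized update time, even against an oblivious adversary and even if it is always at most $n$.
\end{proposition}
\begin{proof}
Take one vertex per row and per column, joined according to $A$, and a clique on $13t$ further vertices. Join each row and column vertex to clique vertices until its degree is $6t$. For a query, delete one edge to the clique at each row selected by $u$ and each column selected by $v$. Read the minimum $3$-cut, and restore the edges.

A $3$-cut that divides the clique has size at least $13t-1\ge12t$. If it does not, and at least three vertices lie outside the part of the clique, its size is at least $3(5t-1)\ge12t$. Every other $3$-cut has two singleton parts $\{z\}$ and $\{z'\}$ outside the clique. Its size is $\deg z+\deg z'$, minus one if they are adjacent. So the minimum is $12t-3$ if $u^\top Av=1$, and at least $12t-2$ otherwise. We use $n=15t$ vertices and $O(t^2)$ updates in total, and the minimum $3$-cut never exceeds $12t$.
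\end{proof}

On these graphs a $(1+1/n)$-approximation determines the exact size. So for $k=3$, under the OMv conjecture, the bounds of Theorems~\ref{thm:exact} and~\ref{thm:approx} cannot be improved to $s^{1-\delta}n^{o(1)}$ and $\eps^{-1+\delta}n^{o(1)}$.

\end{document}
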